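\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\pf}{\noindent\textsc{Proof: }}
\begin{document}

\title{\textbf{Curves of genus 2 and points of finite order}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A torsion pair of order $N$ is a smooth curve $C$ of genus 2 together with a point $P$ of exact order $N$ on its Jacobian. These pairs are parametrized by a threefold $X_N$ defined over $\Q$, the analogue of the modular curve $X_1(N)$. That curve is rational precisely for $N\le10$ and $N=12$, and Mazur showed in 1977 (see \cite{Ma}) that these are the orders of the rational torsion points of elliptic curves over $\Q$. We determine for which $N$ the threefold $X_N$ is rational. The answer is given by the following 2 statements:

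\medskip\noindent
(1) {\it $X_N$ is rational over $\Q$ for $N\le 12$ and for $N=14,15,16,18$.}

\noindent
(2) {\it For every other $N$, a smooth projective model of $X_N$ carries a nonzero holomorphic $3$-form. In particular $X_N$ is not uniruled, even over $\C$.}

\bigskip
The cases $N\le4$ are classical. Elkies \cite{El} parametrized $X_5$, pointing out that only partial parametrizations had been available for primes $>3$. Balakrishnan, Najman, Shnidman and Sutherland \cite{BNSS} survey the known rational torsion in genus 2, remark that $N=6$ is not hard, and propose the study of these threefolds. As far as we know, $X_N$ was not known to be rational for any $N\ge7$. There are special families, for instance in \cite{LPS} for $N=7$. For $N=11$ there is a one-parameter family due to Flynn \cite{Fl}, and further curves are given in \cite{BLP}. In this case the moduli space has a particularly simple description:

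\medskip\noindent
(3) {\it The points $0,P,\dots,5P$ on the Kummer quartic of $C$ define a birational map from $X_{11}$ to the moduli space of six ordered points in $\PP^3$.}

\medskip\noindent
From (1) we deduce:

\medskip\noindent
(4) {\it For every $N\ge3$ occurring in {\rm(1)}, the curves of genus $2$ over $\Q$ whose Jacobian has a rational point of order $N$ and geometric endomorphism ring $\Z$ are Zariski dense in the moduli space of curves of genus $2$.}

\bigskip
The closest earlier work concerns the moduli space $\mathcal A_{1,N}$ of $(1,N)$-polarized abelian surfaces. The threefold $X_N$ lies birationally between $\mathcal A_{1,N}$ and its cover $\mathcal A_{1,N}^{lev}$ given by a canonical level structure. Gross and Popescu \cite{GP1,GP2,GP3,GP4} proved that $\mathcal A^{lev}_{1,N}$ is unirational over $\C$ for $6\le N\le12$, so the same holds for $X_N$. They also proved unirationality over $\C$ for certain intermediate covers when $N=14,16,18,20$. Their model of $\mathcal A_{1,11}^{lev}$ is Klein's cubic, which is not rational. It is studied over $\Q$ in \cite{OY}, and offers another approach to $X_{11}$. We use their theorem on quadrics, and the Pfaffian relations of Sections 3 and 4 are theirs. In the opposite direction, Gritsenko \cite{Gr} constructed 3-forms on $\mathcal A_{1,N}$ for all $N\geq13$ except $14,15,16,18,20,24,30,36$. Thus the new cases of (2) are $N=20,24,30,36$.

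\bigskip
Section 2 introduces $X_N$ and treats $N\le9$. In Section 3 we associate a configuration of vectors to a torsion pair and prove (3). Sections 4 and 5 deal with the even orders and with order 15, which completes the proofs of (1) and (4). Statement (2) is proved in Section 6.

\section{The moduli space of torsion pairs}
Let $X_N$ denote the coarse moduli space of torsion pairs of order $N$. It is open in the moduli space of principally polarized abelian surfaces with a point of order $N$. Over $\C$ the latter is the quotient of the Siegel upper half space $\mathbb H_2$ by the group $\Gamma_1(N)\subset Sp_4(\Z)$ fixing a given primitive vector modulo $N$. So $X_N$ is a geometrically irreducible threefold. For $N\ge3$ a general pair has no nontrivial automorphism, and there is a universal pair over a dense open subset.

We will use repeatedly the following fact. If elements of the function field $\Q(X)$ of a geometrically irreducible variety separate the complex points of a dense open subset, they generate $\Q(X)$. In particular, a generically injective rational map of such threefolds, defined over $\Q$, is birational over $\Q$.

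\begin{teo}\label{small}
$X_N$ is rational over $\Q$ for $N\le9$.
\end{teo}

We need some notation. Let $C$ be the curve $y^2=f$, with $f$ a binary sextic without multiple roots. If a quadratic form $u$ divides $v^2-f$, where $v$ is a cubic form, let $[u,v]$ be the class of the divisor $\{u=0,\ y=v\}$ minus the canonical class. This class is nonzero, and it determines $u$ up to a constant and $v$ modulo $u$. We have $[u,-v]=-[u,v]$, and if $v^2-f=uu'u''$, then $[u,v]+[u',v]+[u'',v]=0$. Part (b) of the next lemma is a form of Cantor's addition algorithm \cite{Ca}.

\begin{lema}\label{chain}
Let $u_1,u_2$ be quadratic and $\ell_2,m_2$ linear forms. Put $v_1=u_2m_2-u_1\ell_2$, suppose that $f=v_1^2-4u_1^2u_2$ has no multiple root, and let $P=[u_1,v_1]$.

\noindent{\rm(a)} Over $\C$, the pair $(C,P)$ determines $(u_1,u_2,\ell_2,m_2)$ up to a linear substitution and a scaling $(au_1,a^{-2}u_2,a^{-1}\ell_2,a^2m_2)$.

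\noindent{\rm(b)} Suppose that for $2\le j\le n$ there are linear forms $\ell_j,m_j$ with
\[ v_{j-1}=u_jm_j-u_1\ell_j,\qquad v_j=u_jm_j+u_1\ell_j,\qquad u_{j+1}=u_{j-1}+\ell_jm_j. \]
Then $jP\neq0$ for $1\le j\le n+1$. If $\ell_n=0$, then $2nP=0$. If $u_{n+1}$ is proportional to $u_n$, then $(2n+1)P=0$.
\end{lema}

\pf An isomorphism of curves is given by a linear substitution, into which a constant factor of $y$ can be absorbed. For fixed $f$, the points $P$ and $2P=[u_2,-v_1]$ determine $u_1$ and $u_2$ up to constants. They determine the divisor of $y-v_1$, hence $v_1$ and $u_1^2u_2$. A common root of $u_1$ and $u_2$ would be a multiple root of $f$, so $\ell_2$ and $m_2$ are determined by $u_1,u_2,v_1$. This proves (a).

In (b) we have $v_j^2-v_{j-1}^2=4u_1u_j(u_{j+1}-u_{j-1})$, so $f=v_j^2-4u_1u_ju_{j+1}$. Moreover $v_j\equiv v_{j-1}$ modulo $u_1$ and $v_j\equiv-v_{j-1}$ modulo $u_j$. By induction $jP=[u_j,v_j]$ and $(j+1)P=[u_{j+1},-v_j]$, which gives the assertions. \qed

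\bigskip\noindent
\textsc{Proof of Theorem \ref{small}:} The case $N=1$ is due to Igusa \cite{Ig}. We write binary forms as polynomials in $x$. For $N=2,3,4$ consider the following curves, with $g=\sum g_ix^i$ and $P$ lying over $x=0,\infty$:
\[
\begin{array}{c|l|c|l}
N&f&\deg g&\text{invariants}\\ \hline
2&xg&4&g_0g_2/g_1^2,\quad g_2g_4/g_3^2,\quad g_1g_3/g_2^2\\
3&g^2-cx^3&3&g_0g_2/g_1^2,\quad g_1g_3/g_2^2,\quad c/(g_1g_2)\\
4&(x+1)^2g^2-4x^2g&2&g_0,\quad g_2,\quad g_1
\end{array}
\]
The points are $[x,0]$, $[x,g]$ and $[x,(x+1)g]$ respectively. For $N=2,3$ the listed monomials generate the invariants for rescaling $x$ and $y$. For $N=4$, Lemma \ref{chain} with $\ell_2=0$ shows that no rescaling remains. The inversion $x\mapsto1/x$ exchanges the first two invariants and fixes the third. Hence $X_N$ is birational to the quotient of affine 3-space by this exchange, which is rational.

For $N\ge5$ write $u=u_1$. For $N=5$ take $u$ arbitrary, $u_2=u+x$ and $(\ell_2,m_2)=(x,1)$. Then $u_3=u_2$. For $N\ge6$ take a linear polynomial $\ell$ and put
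\[ u_2=u+x\ell,\qquad(\ell_2,m_2)=(\ell,1),\qquad(\ell_3,m_3)=(x-\ell-1,x). \]
The equations of Lemma \ref{chain}(b) hold with $u_3=u+\ell$ and $u_4=u+x(x-1)$. If moreover $\delta u=(x-1)n-\ell$ for a constant $\delta$ and a linear polynomial $n=rx+s$, they also hold with $(\ell_4,m_4)=((\delta-2)x+\ell+1+n,\,n)$. In this case, for any constant $\kappa$,
\[ u_5-\kappa u_4=(1-\kappa-\delta-\delta n)u+x\big(n^2+(\delta-1)n-\kappa(x-1)\big). \]
We obtain the following families, each with 3 free parameters:
\[
\begin{array}{c|c|l|c}
N&\text{parameters}&\text{definition}&\text{relation}\\ \hline
6&u&\ell=x-1&\ell_3=0\\
7&\ell,\kappa&(\kappa-1)u=x(x-1)-\kappa\ell&u_4=\kappa u_3\\
8&n,\delta&\delta u=xn+(\delta-2)x+1&\ell_4=0\\
9&n,\delta&\delta ru=n^2+(\delta-1)n-\kappa(x-1),\quad\kappa=1-\delta-\delta s&u_5=\kappa u_4
\end{array}
\]
For $N=8,9$ we put $\ell=(x-1)n-\delta u$, which has degree $\le1$. The general $f$ has no multiple root, as the following members show:
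\[
\begin{array}{c|l|l}
5&u=x^2+1&(x^3-x^2-1)^2-4(x^2+1)^2(x^2+x+1)\\
6&u=x^2+1&-x(x+1)(7x^4-5x^3+12x^2-4x+4)\\
7&\ell=1,\ \kappa=2&x^2-4(x^2-x-2)^2(x^2-2)\\
8&n=x+1,\ \delta=1&-(x+1)(2x^2-x+1)(2x^3-5x^2+4x-5)\\
9&n=x,\ \delta=-1&x^6-16x^5+152x^4-516x^3+656x^2-352x+68
\end{array}
\]
By Lemma \ref{chain}(b), $P$ has exact order $N$.

It remains to see that the pair determines the parameters. For $N=5$ the identity $u_2=u_3$ forces $a^3=1$ in Lemma \ref{chain}(a). For $N\ge6$ the congruence $u_2\equiv u_1$ modulo $\ell_2$ does the same. A scaling with $a^3=1$ is a scalar substitution, so only a substitution remains. It preserves the linear forms $m_2$ and $\ell_2$, respectively $m_2$ and $(u_2-u_1)/\ell_2$. These are the two coordinates, so it is the identity. Thus $u$ and $\ell$ are determined. For $N=7$ we get $\kappa=u_4/u_3$. For $N=8,9$ we get $\delta=-\ell(1)/u(1)$, where $u(1)\ne0$ in general, and then $n$. \qed

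\section{The configuration of a torsion pair}
From now on $N\ge10$. Write $\ee(z)=e^{2\pi iz}$. Every complex torsion pair is of the form
\[ A=\C^2/(\Z^2+\tau\Z^2),\qquad P=\tau e_1/N, \]
with $\tau\in\mathbb H_2$. Put $q=\ee(\tau_{11}/2N^2)$ and $w=\tau_{12}/N$. Let $\vartheta$ be the odd Jacobi theta function of modulus $\tau_{22}$. Choose a basis $\Theta=(\Theta_0,\Theta_1)$ of the theta functions of second order of this modulus such that
\[ \vartheta(z+z')\vartheta(z-z')=[\Theta(z),\Theta(z')], \]
where the bracket is the $2\times2$ determinant. For $z\in\C^2$, $r\in\Z$ and $j\in\frac12\Z$ define
\begin{align*}
\xi_r(z)&=\sum_{m\in r+N\Z}q^{m^2}\,\ee(mz_1/N)\,\vartheta(z_2+mw),& x_r&=\xi_r(0),\\
K_j(z)&=\sum_{m\in j+N\Z}q^{2m^2}\,\ee(2mz_1/N)\,\Theta(z_2+mw),& c_j&=K_j(0).
\end{align*}
Finally let $k_j=(c_j,c_{j+N/2})\in\C^4$. Both $x_r$ and $k_j$ have period $N$, and $x_{-r}=-x_r$, $k_{-j}=k_j$.

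These quantities have the following meaning. The function $\xi_0$ is an odd theta function of $A$, and $x_r=q^{r^2}\xi_0(rP)$. The components of $K=(K_0,K_{N/2})$ are a basis of the theta functions of second order of $A$, and $k_j=q^{2j^2}K(jP)$ for $j\in\Z$. So $k_j$ represents the image of $jP$ on the Kummer surface. We call the vectors $k_j$ the {\it configuration} of the pair.

Substituting $m=a+b$ and $m'=a-b$ in the product of the two series, we get for $i\pm j\in\Z$
\begin{equation}\label{add}
\xi_{i+j}\,\xi_{i-j}=[K_i,c_j]+[K_{i+N/2},c_{j+N/2}].
\end{equation}
At $z=0$ this says $x_{i+j}x_{i-j}=\langle k_i,k_j\rangle$ for the standard symplectic form on $\C^4$. Hence
\[ p(i_1,i_2,i_3,i_4):=\det(k_{i_1},k_{i_2},k_{i_3},k_{i_4}) \]
is the Pfaffian of the matrix $(x_{i_a+i_b}x_{i_a-i_b})$. Here the arguments are all in $\Z$ or all in $\frac12+\Z$.

\begin{lema}\label{lead}
{\rm(a)} For $0<r<N/2$ the leading term of $x_r$ in $q$ is $q^{r^2}\vartheta(rw)$.

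\noindent{\rm(b)} For $0\le i_1<i_2<i_3<i_4<N/2$, the series $p(i_1,\dots,i_4)$ is nonzero, of order $2\sum i_a^2+N^2-2N(i_3+i_4)$ in $q$.

\noindent{\rm(c)} If $N$ is odd, the $i_a$ are integers and $2s\equiv\sum i_a \pmod N$ with $s\in\Z$, then
\[ p(i_1,i_2,i_3,i_4)=p(i_1-s,i_2-s,i_3-s,i_4-s). \]
\end{lema}

\pf (a) is clear. For $0\le j<N/2$ the vectors $c_j$ and $c_{j+N/2}$ have orders $2j^2$ and $2(N/2-j)^2$. So the Laplace expansion of $p$ has a unique term of lowest order, namely $[c_{i_1},c_{i_2}][c_{i_3+N/2},c_{i_4+N/2}]$. Its leading coefficient is, up to sign,
\[ \vartheta((i_1+i_2)w)\,\vartheta((i_2-i_1)w)\,\vartheta((N-i_3-i_4)w)\,\vartheta((i_4-i_3)w)\neq0. \]
This gives (b). The shift in (c) leaves the differences of the arguments unchanged and sends $i_1+i_2$ to $-(i_3+i_4)$, and similarly for the other pairs. So it preserves each of the 3 terms of the Pfaffian. \qed

\bigskip
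The following is a reformulation of results of Gross and Popescu.

\begin{prop}\label{inj}
A general torsion pair is determined by the linear relations among the $k_j$, $j\in\Z$, together with, if $N$ is even, those among the $k_j$, $j\in\frac12+\Z$.
\end{prop}

\pf The $\xi_r$ are a basis of sections for a polarization of type $(1,N)$ on the cover $B=\C^2/(N\Z e_1+\Z e_2+\tau\Z^2)$ of $A$. By the main theorem of \cite{GP1}, a general $(1,N)$-polarized abelian surface with $N\ge10$ is embedded in $\PP^{N-1}$ with ideal generated by quadrics. This applies to $B$ for a general pair, since every such polarized surface arises in this way.

Translation by $e_1$ multiplies $\xi_r$ by $\ee(r/N)$, and translation by $P$ shifts the coordinates cyclically. So the quadrics containing $B$ are spanned by those of the form $\sum_jv_j\xi_{i+j}\xi_{i-j}$ with $i$ fixed. For odd $N$ it suffices to take $i\in\Z$. The four components of $K_i$ and $K_{i+N/2}$ are linearly independent functions. By (\ref{add}), such a quadric therefore contains $B$ if and only if $\sum v_jk_j=0$. Hence the relations determine $B\subset\PP^{N-1}$, and with it the two translations. From these we recover $A=B/\langle e_1\rangle$, its polarization and $P$. \qed

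\bigskip
The pair does not change if we add $N$ to $\tau_{11}$. For even $N$ this multiplies $x_r$ by $\ee(r^2/2N)$. For odd $N$, adding $2N$ multiplies $k_j$ ($j\in\Z$) by $\ee(2j^2/N)$, up to an automorphism of $\C^4$ independent of $j$. Iterating, we see that the substitutions
\begin{equation}\label{twist}
x_r\mapsto\zeta^{r^2}x_r\quad(N\text{ even},\ \zeta^{2N}=1),\qquad k_j\mapsto\zeta^{j^2}k_j\quad(N\text{ odd},\ \zeta^N=1)
\end{equation}
amount to other choices of $\tau$ for the same pair.

\begin{teo}\label{eleven}
The Kummer images of $0,P,\dots,5P$ define a birational map over $\Q$ from $X_{11}$ to the moduli space of six ordered points in $\PP^3$. In particular $X_{11}$ is rational over $\Q$.
\end{teo}

\pf For a general pair any four of the points are independent, by Lemma \ref{lead}(b). Taking the first five as a projective basis, the sixth gives a rational map $X_{11}\dashrightarrow\PP^3$ defined over $\Q$.

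Suppose two general pairs have the same image. Then their configurations satisfy $k_j'=\lambda_jgk_j$ with $g\in GL_4(\C)$, $\lambda_0=1$ and $\lambda_{-j}=\lambda_j$. Lemma \ref{lead}(c) gives
\[ p(0,j,2j,4j)=p(2j,3j,4j,5j). \]
Hence $\lambda_j=\lambda_{3j}\lambda_{5j}$ for $j\not\equiv0$. The sequence $\mu_i=\lambda_{2^i}$ has period 5, and the last equation becomes $\mu_{i+2}=\mu_i\mu_{i+1}$. The number of such sequences in $\C^*$ is $|\det(M^5-1)|=11$, where $M=\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$. So they are exactly the 11 sequences given by $\lambda_j=\zeta^{j^2}$. By (\ref{twist}) and Proposition \ref{inj} the two pairs coincide. \qed

\bigskip
For the other orders we need more functions defined over $\Q$. Give $x_r$ the {\it weight} $r^2$ and $p(i_1,\dots,i_4)$ the weight $\sum i_a^2$. For odd $N$, a Laurent monomial in the nonzero $p$ with integer arguments is called {\it admissible} if it has degree 0 and weight divisible by $N$. For $N=2d$, a Laurent monomial in $x_1,\dots,x_{d-1}$ is called {\it admissible} if it has degree 0 and weight divisible by $2N$.

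In the even case $dP=[e-e']$ for a unique pair of Weierstrass points. Let $X_N'$ be the double cover of $X_N$ given by choosing one of them, and $\iota$ its involution. It is geometrically irreducible, since the transvection along $\tau e_1$ fixes $P$ and exchanges $e$ and $e'$.

\begin{prop}\label{field}
{\rm(a)} For odd $N$, the admissible monomials belong to $\Q(X_N)$.

\noindent{\rm(b)} For $N=2d$, the admissible monomials generate $\Q(X'_N)$, and $\iota$ acts on them by $x_r\mapsto x_{d-r}$.
\end{prop}

\pf Let $M$ be a symmetric line bundle on an abelian variety over a field, trivialized at the origin. There is a unique isomorphism $[j]^*M\cong M^{j^2}$ compatible with the trivialization. Thus the value of a section at $jP$ lies in $M_P^{j^2}$. Consequently a monomial of degree 0 and weight 0, formed from the values of one section or from determinants of values of a basis, is an element of the ground field independent of all choices. Over $\C$ it is the same monomial in the values of the corresponding theta functions, because the factor of automorphy of $\theta(jz)$ is the $j^2$-th power of that of $\theta(z)$.

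We apply this to the universal pair over the function field. In case (a), $M$ is twice the principal polarization. In case (b), $M$ is given by the theta divisor $C-e$. The factors $q^{2j^2}$ and $q^{r^2}$ cancel in weight 0. Every admissible monomial can be brought to weight 0 without changing its value. Indeed, replacing an index $r$ by $r+N$ changes the weight by $N(N+2r)$, and these numbers generate $N\Z$ for odd $N$ and $2N\Z$ for even $N$. So the admissible monomials are defined over $\Q$.

Let $N=2d$. The theta divisors $C-e$ and $C-e'$ differ by translation by $dP$, and are the zero sets of $\xi_0$ and $\xi_d$. Hence $\iota$ acts by $x_r\mapsto x_{r+d}=-x_{d-r}$.

The admissible monomials determine $(x_r)$ up to a common factor and a substitution (\ref{twist}). The $x_r$ determine the two matrices $(\langle k_i,k_j\rangle)$ with integral and with half-integral indices. By Lemma \ref{lead}(b) the kernels of these matrices are the relations of Proposition \ref{inj}. So the admissible monomials determine a general pair. They also separate the two points over it, since $\iota$ inverts $(x_{d-1}/x_1)^{2N}$, which is not constant by Lemma \ref{lead}(a). \qed

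\section{Pairs of even order}

\begin{teo}\label{even}
$X_N$ is rational over $\Q$ for $N=10,12,14,16,18$.
\end{teo}

Let $N=2d$ and put $(rs)_\pm=x_rx_s\pm x_{d-r}x_{d-s}$. Adding to or subtracting from (\ref{add}) the same equation with $i+d$ in place of $i$, we get
\[ x_{i+j}x_{i-j}\pm x_{i+j+d}x_{i-j+d}=[c_i\pm c_{i+d},\,c_j\pm c_{j+d}]. \]
So these two matrices have rank $\le2$, as in \cite{GP1}. Their Pfaffians with indices in $\{0,\dots,4\}$ give, for either choice of sign throughout,
\[
\begin{array}{ll}
R_1:&(11)(51)-(22)(42)+(33)(31)=0,\\
R_2:&(11)(62)-(22)(53)+(44)(31)=0,\\
R_3:&(11)(71)-(33)(53)+(44)(42)=0,\\
R_4:&(22)(71)-(33)(62)+(44)(51)=0,\\
R_5:&(31)(71)-(42)(62)+(53)(51)=0.
\end{array}
\]
We write $R_i^\pm$ for the two versions, $R_i'$ for their sum and $R_i''$ for their difference. Put $t_j=x_{d-j}/x_j$ for $0<j<d/2$, and
\[
\begin{array}{lll}
n_1=x_1^3x_5,&n_2=x_2^3x_4,&n_3=x_3^3x_1,\\
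m_1=x_1^2x_2x_6,&m_2=x_2^2x_3x_5,&m_3=x_4^2x_1x_3.
\end{array}
\]
The ratios $n_i/n_j$ and $m_i/m_j$ are admissible of order 0 in $q$, whenever the indices occurring are $<d$. The involution inverts each $t_j$. By Lemma \ref{lead}(a), $t_j$ has order $d(d-2j)$, and its leading coefficient tends to $(d-j)/j$ for $w\to0$. The {\it limit} of an equation will mean its coefficient vector after dividing by the lowest power of $q$ and letting $q\to0$, then $w\to0$.

The $t_j$ and the $x_j/x_1$ with $2\le j\le d/2$ are a basis of the group of monomials of degree 0. The admissible monomials form a subgroup of index $2N$. Hence $d-2$ admissible monomials generate this subgroup if their matrix of exponents has determinant $\pm2N$.

\begin{lema}\label{inv}
Suppose $\Q(X_N')=\Q(s_1,s_2,s_3)$, where $\iota$ inverts $s_1$ and $s_2$, and either inverts $s_3$ or multiplies it by a monomial $m$ in $s_1,s_2$. Then $X_N$ is rational over $\Q$.
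\end{lema}

\pf If $\iota$ inverts $s_i$, it changes the sign of $\sigma_i=(1-s_i)/(1+s_i)$. So the fixed field is generated by $\sigma_1^2$, $\sigma_2/\sigma_1$ and either $\sigma_3/\sigma_1$ or $(1+m)s_3$. \qed

\bigskip\noindent
\textsc{Proof of Theorem \ref{even}:} We verify the hypothesis of Lemma \ref{inv} by means of Proposition \ref{field}(b).

\medskip\noindent
{\it $N=10$.} The admissible monomials are generated by $s_1=t_1^4$, $s_2=t_1t_2$ and $s_3=t_2(x_2/x_1)^5$, the determinant being $4\cdot5$. We have $\iota s_3=s_3s_2^3/s_1^2$.

\medskip\noindent
{\it $N=12$.} Generators are $s_1=t_1$, $s_2=t_2^2$, $s_3=x_2^3x_4/x_1^4$ and $\nu=(x_3/x_1)^3$, with determinant $2\cdot4\cdot3$. The relation $R_1^+$ reads
\[ s_1(1+s_1^2)-s_3(1+s_2)+\nu(1+s_1)=0, \]
which eliminates $\nu$. We have $\iota s_3=s_3s_2/s_1^4$.

\medskip\noindent
{\it $N=14$.} Generators are $s_1=t_1t_2$, $s_2=t_3/t_1$, $s_3=t_1^4$, $n_1/n_3$ and $n_2/n_3$, with determinant $4\cdot7$. The relations $R_1'$ and $R_1''$ are
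\begin{align*}
n_1(1+t_1^3/t_2)-n_2(1+t_2^3/t_3)+n_3(1+t_1t_3^3)&=0,\\
n_1(t_1/t_2+t_1^2)-n_2(t_2/t_3+t_2^2)+n_3(t_3^2+t_1t_3)&=0.
\end{align*}
After dividing the second by $t_3^2$, all coefficients lie in $\Q(s_1,s_2,s_3)$. The limits are $(1,-1,1)$ and $(\frac{12}5,-\frac{15}8,\frac{16}9)$, so the equations are independent. Hence the ratios of the $n_i$ lie in $\Q(s_1,s_2,s_3)$.

\medskip\noindent
{\it $N=16$.} Generators are $s_1=t_1^2$, $s_2=t_2$, $s_3=t_3/t_1$, $m_2/m_1$, $m_3/m_1$ and $\nu=x_2x_4^3/(x_1^3x_7)$, with determinant $2\cdot16$. The relations $R_2^+$ and $R_4^+$ are
\begin{align*}
m_1(1+t_1^2)-m_2(1+t_2^2)+m_3(1+t_1t_3)&=0,\\
m_1(1+t_2^2)\,t_1/t_2-m_2(1+t_3^2)\,t_2/t_3+m_3(t_3+t_1)&=0,
\end{align*}
with limits $(1,-1,1)$ and $(\frac73,-\frac95,\frac53)$. Dividing the second by $t_3$, we see as before that the ratios of the $m_i$ lie in $\Q(s_1,s_2,s_3)$. So does $\nu$, since $R_3^+$ reads
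\[ 1+t_1^2-\Big(\frac{m_2}{m_1}\Big)^2\,\frac{t_2^2(1+t_3^2)}{t_1t_3}+\nu(1+t_2)=0. \]

\medskip\noindent
{\it $N=18$.} Generators are $s_1=t_1t_4$, $s_2=t_2/t_4$, $s_3=t_3t_4$, $s_4=t_4^4$, $m_2/m_1$, $m_3/m_1$ and $n_3/n_1$, with determinant $4\cdot9$. The relations $R_2'$ and $R_5''$ are
\begin{align*}
m_1(1+s_1^2s_2/s_3)-m_2(1+s_2^2s_3)+m_3(1+s_1s_3)&=0,\\
m_1(1+s_2s_3)\,s_1/s_3-m_2s_2(1+s_3)+m_3(s_1+s_3)&=0,
\end{align*}
with limits $(1,-1,1)$ and $(4,-\frac{14}5,\frac52)$. So the ratios of the $m_i$ lie in $\Q(s_1,s_2,s_3)$. Next, $R_2''$ is
\[ s_4\,(m_1s_2/s_3-m_2s_2^2+m_3)+(m_1s_1^2-m_2s_3+m_3s_1s_3)=0. \]
The second bracket is nonzero, since $m_2s_3$ is its only term of lowest order. Hence $s_4\in\Q(s_1,s_2,s_3)$. Finally $n_2/n_1=m_2^2s_3/(m_1m_3s_4)$, and $R_1'$ reads
\[ n_1(1+s_1^3/s_4)-n_2(1+s_2^3s_4)+n_3(1+s_1s_3^3/s_4)=0. \]
This eliminates $n_3/n_1$. In the last three cases $\iota$ inverts $s_1,s_2,s_3$. \qed

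\section{Pairs of order 15}

\begin{teo}\label{fifteen}
$X_{15}$ is rational over $\Q$.
\end{teo}

For the proof we bring the configuration into a normal form. Identify $\Z/15$ with $\Z/3\times\Z/5$, and for $i\in\Z/3$ put
\[ z_i=k_{(i,0)},\qquad u_i=k_{(i,1)},\qquad v_i=k_{(i,2)}. \]
Note that $z_{-1}=z_1$. Define linear forms $H_1=\det(u_0,u_1,u_{-1},\cdot\,)$ and $H_2=\det(v_0,v_1,v_{-1},\cdot\,)$, and let $D(i,j,l)=\det(z_i,u_{j+1},u_{j-1},v_l)$. Apply Lemma \ref{lead}(c) to the quadruples
\begin{gather*}
(0,1),(1,1),(-1,1),(-i,-2);\qquad(0,2),(1,2),(-1,2),(i,1);\\
(i,0),(j+1,1),(j-1,1),(l,2).
\end{gather*}
The result is
\begin{gather}
H_1(v_i)=-H_2(z_i),\qquad H_2(u_i)=H_1(z_i),\label{H}\\
D(i,j,l)=D(i-j-l,\,-i-l,\,i+j-l).\label{D}
\end{gather}
Rescale the determinant so that $H_1(z_1)=1$, and write
\[ H_1(z_0)=a,\qquad H_2(z_1)=c,\qquad H_2(z_0)=bc. \]
Before rescaling, $H_1(z_0),H_1(z_1),H_2(z_0),H_2(z_1)$ are up to sign
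\[ p(0,1,4,6),\quad p(1,4,5,6),\quad p(0,2,3,7),\quad p(2,3,5,7), \]
of orders $31,51,49,39$. So $a$ has order $-20$ and $b$ has order 10. In particular $a+2b$ and
\[ S=ab(a+b)-2,\qquad\Pi=(a^3-1)(b^3-1) \]
are nonzero. Put also $F=4-a^3-3a^2b$ and $G=4-b^3-3ab^2$. Expanding gives
\begin{equation}\label{FG}
FG=3S^2+4\Pi.
\end{equation}

Let $e_1=-v_0/bc$ and $e_2=u_0/a$. On the plane $H_1=H_2=0$ use the bracket $[g,g']=\det(e_1,e_2,g,g')$. By (\ref{H}) there are vectors $g_{\pm1},f_{\pm1},m,n$ in this plane with
\[ u_\epsilon=e_2+g_\epsilon,\quad v_\epsilon=-ce_1+f_\epsilon,\quad z_0=ae_1+bce_2+m,\quad z_1=e_1+ce_2+n, \]
where $\epsilon=\pm1$. The definitions of $H_1$ and $H_2$ give $[g_1,g_{-1}]=-1/a$ and $[f_1,f_{-1}]=-1/bc$. Hence the configuration is determined up to $GL_4$ by $a,b,c$ and the 8 numbers
\[ \alpha_\epsilon=\epsilon[f_\epsilon,g_{-\epsilon}],\quad\beta_\epsilon=\epsilon[f_{-\epsilon},g_{-\epsilon}],\quad\mu_\epsilon=\epsilon[m,g_{-\epsilon}],\quad\nu_\epsilon=\epsilon[n,g_{-\epsilon}]. \]
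Write $\alpha=\alpha_1+\alpha_{-1}$ and $\alpha'=\alpha_1-\alpha_{-1}$, and similarly for $\beta,\mu,\nu$. Note that
\begin{equation}\label{br}
[f_\delta,g_\epsilon]=\det(u_0,u_\epsilon,v_0,v_\delta)/abc.
\end{equation}

\begin{lema}\label{sys}
Put $\varphi=b(\alpha+\beta)$, $\chi=a(\beta-\alpha)$ and $\kappa=ab(\alpha'+\beta')/S$. Then $\kappa\ne0$ and
\begin{gather}
F\varphi+S\chi=4c^2(b^3-1),\qquad S\varphi-G\chi=4c^{-3}(a^3-1),\label{lin}\\
F\varphi^2-2S\varphi\chi-G\chi^2=4\Pi(a-b)\kappa^2.\label{conic}
\end{gather}
Moreover $a,b,c,\varphi,\chi,\kappa$ determine a general configuration up to $GL_4$.
\end{lema}

\pf By (\ref{D}) we have $D(1,\epsilon,-\epsilon)=D(1,0,0)$, $D(0,\epsilon,0)=D(1,0,\epsilon)$ and $D(0,\epsilon,\epsilon)=D(1,-\epsilon,0)$. In our coordinates these read
\begin{align*}
a(\beta_\epsilon+c\nu_\epsilon)&=-bc^2/a-bc\nu,\\
abc\,\mu_\epsilon&=-c^2/a-\alpha_\epsilon-\beta_{-\epsilon}-c\nu,\\
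a(a\alpha_\epsilon+c\mu_\epsilon)&=abc\,\nu_{-\epsilon}.
\end{align*}
Adding and subtracting the equations for $\epsilon=\pm1$, we get
\begin{equation}\label{six}
\begin{aligned}
a\beta+(a+2b)c\nu&=-2bc^2/a,&\qquad\beta'+c\nu'&=0,\\
\alpha+\beta+abc\mu+2c\nu&=-2c^2/a,&abc\mu'+\alpha'-\beta'&=0,\\
a\alpha+c\mu&=bc\nu,&a\alpha'+c\mu'+bc\nu'&=0.
\end{aligned}
\end{equation}
Eliminating $\mu$ and $\nu$ from the left column gives
\[ (a+2b)(1-a^2b)\alpha+(2b-a-a^2b^2)\beta=2c^2(b^3-1), \]
which is the first equation of (\ref{lin}).

The vectors $k_{7j}$ also satisfy Lemma \ref{lead}(c), and passing to them replaces $(u_i,v_i)$ by $(v_i,u_{-i})$. This replaces $(a,b,c)$ by $(b,a,-1/c)$ and, by (\ref{br}), $(\alpha,\beta)$ by $(-c\beta,c\alpha)$. It turns the first equation of (\ref{lin}) into the second.

The right column of (\ref{six}) gives $(a^2b-1)\alpha'=(ab^2-1)\beta'$, that is
\begin{equation}\label{odd}
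\beta'+\alpha'=S\kappa/ab,\qquad\beta'-\alpha'=(a-b)\kappa.
\end{equation}
Now $\beta'-\alpha'=[f_1-f_{-1},g_1-g_{-1}]$. By (\ref{br}) this is a nonzero multiple of a signed sum of $p(1,3,6,7)$, $p(1,2,3,6)$, $p(3,4,6,7)$ and $p(2,3,4,6)$. Their orders are $25,55,55,55$, so $\kappa\neq0$.

The Pl\"ucker relation for $f_{\pm1},g_{\pm1}$ says $\alpha_1\alpha_{-1}-\beta_1\beta_{-1}=1/abc$. By (\ref{odd}) it becomes
\[ (a-b)S\kappa^2=4/c+\varphi\chi. \]
The product of the two equations (\ref{lin}) is $(F\varphi+S\chi)(S\varphi-G\chi)=16\Pi/c$. Eliminating $c$, using (\ref{FG}) and dividing by $S$, we obtain (\ref{conic}). The last assertion follows from (\ref{six}) and (\ref{odd}), since $a+2b\ne0$. \qed

\bigskip\noindent
\textsc{Proof of Theorem \ref{fifteen}:} Let $E(\varphi,\chi)$ be the quadratic form on the left of (\ref{conic}). By (\ref{FG}), the substitution $(\varphi,\chi)\mapsto(S\varphi-G\chi,\,3S\chi-F\varphi)$ has determinant $-4\Pi$ and multiplies $E$ by $-4\Pi$. Define
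\[ T=a^3,\qquad s=\frac ba,\qquad U=\frac{a(S\varphi-G\chi)}{4\Pi\kappa},\qquad V=\frac{a(3S\chi-F\varphi)}{4\Pi\kappa}. \]
Then $E(U,V)=a^2(b-a)$. Written out, this is
\begin{equation}\label{Y}
4(U^2+UV-V^2)=T\big((1+3s)U^2+2s(1+s)UV-s^2(s+3)V^2+s-1\big).
\end{equation}
The equation is linear in $T$ with coprime coefficients. So it defines a geometrically irreducible threefold $Y$, rational over $\Q$.

The weights in $\Z/3\times\Z/5$ are $(2,0)$ for $a$ and $b$, and $(0,4)$ for $c$. By (\ref{br}) they are $(0,3)$ for $\varphi,\chi$ and $(2,3)$ for $\kappa$. Hence $T,s,U,V$ are rational functions of admissible monomials. By Proposition \ref{field}(a) they define a rational map $X_{15}\dashrightarrow Y$ over $\Q$.

Suppose two general pairs have the same image. Applying (\ref{twist}) with a cube root of unity, we may assume that they have the same $a$, hence the same $b$, $\varphi/\kappa$ and $\chi/\kappa$. The quotient of the two equations (\ref{lin}) then determines $c^5$. Applying (\ref{twist}) with a fifth root of unity, we may assume that they also have the same $c$. Now (\ref{lin}) determines $\kappa$, $\varphi$ and $\chi$. By Lemma \ref{sys} and Proposition \ref{inj} the pairs coincide. So the map is birational. \qed

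\bigskip
Theorems \ref{small}, \ref{eleven}, \ref{even} and \ref{fifteen} together give statement (1). Statement (4) is contained in the following corollary.

\begin{cor}
Let $3\le N\le12$ or $N=14,15,16,18$. There is a family of torsion pairs of order $N$ over a dense open subset of $\mathbb A^3_\Q$ which dominates the moduli space of curves of genus $2$. Its rational members whose Jacobian has geometric endomorphism ring $\Z$ are Zariski dense.
\end{cor}

\pf Take the universal pair. The generic Jacobian has geometric endomorphism ring $\Z$. This persists under specialization at the rational points outside a thin set (see \cite{No}), and these are dense by Hilbert's irreducibility theorem. \qed

\section{The remaining orders}

\begin{teo}\label{neg}
If $N=13$, $N=17$ or $N\ge19$, every smooth projective model of $X_N$ has positive geometric genus.
\end{teo}

The surface $B$ in the proof of Proposition \ref{inj} is the dual of $A/\langle P'\rangle$, where $P'$ is the point of order $N$ defining the cover. More simply, $(A,P)\mapsto(A/\langle P\rangle)^\vee$ is a dominant, generically finite map $X_N\to\mathcal A_{1,N}$. By \cite{Gr} the target has positive geometric genus for the $N$ in question, except possibly for $N=20,24,30,36$. A cusp form of weight 3 defines a holomorphic 3-form on every smooth projective model (see \cite{Fr1}, Satz III.2.6). So it suffices to construct a nonzero cusp form of weight 3 for $\Gamma_1(N)$ in these 4 cases. We use quaternary theta series with a harmonic coefficient, as in Yoshida's construction \cite{Yo}.

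Let $Q$ be a positive definite quadratic form on a 4-dimensional $\Q$-vector space $V$, and $(x,y)=Q(x+y)-Q(x)-Q(y)$. Let $\omega$ be an alternating form on $V\otimes\C$. For a function $\phi$ on $V^2$, supported on a lattice and periodic under a lattice, put
\[ \theta_\phi(\tau)=\sum_{x,y\in V}\phi(x,y)\,\omega(x,y)\,\ee\big(\tau_{11}Q(x)+\tau_{12}(x,y)+\tau_{22}Q(y)\big). \]
The group $Sp_4(\Z)$ acts on such functions by the Weil representation $r$. We use the following standard facts (see \cite{We}, \cite{Fr2}).

\medskip\noindent
(i) The map $\phi\mapsto\theta_\phi$ is equivariant for the action in weight 3, since $\omega$ is pluriharmonic and transforms under $GL_2$ by the determinant.

\noindent
(ii) There are Heisenberg operators $h(\xi)$, $\xi\in V\otimes\Z^4$, composed of translations and multiplications by characters. They satisfy
\[ h(\xi)h(\xi')=\ee(\tfrac12\langle\xi,\xi'\rangle)\,h(\xi+\xi'),\qquad r(\gamma)h(\xi)r(\gamma)^{-1}=h(\gamma\xi). \]
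For one of the standard basis vectors $v\in\Z^4$, the operator $h(z\otimes v)$ translates the first variable by $z$.

\noindent
(iii) If $L$ is an even lattice whose dual $\Lambda$ satisfies $mQ(\Lambda)\subset\Z$, where $m\ge3$, then the principal congruence subgroup $\Gamma(m)$ fixes all functions on $(\Lambda/L)^2$.

\medskip\noindent
Since $\omega$ vanishes on dependent pairs, no $\theta_\phi$ has a singular Fourier coefficient. By (i), $\theta_\phi$ is therefore a cusp form for the stabilizer of $\phi$. We take $\Gamma_1(N)$ to be the stabilizer of $v$ modulo $N$.

\begin{lema}\label{level}
Let $L,\Lambda,m$ be as in {\rm(iii)}, and let $\psi$ be a function on $\Lambda/L$ fixed by the Weil representation of $SL_2(\Z)$. Let $\zeta\in\Lambda$ and suppose that $n$ divides $mQ(\zeta)$. Then $\phi=1_{\Lambda+\zeta/n}\otimes\psi$ is fixed by $\Gamma_1(N)$, where $N=mn$.
\end{lema}

\pf Put $\phi_0=1_\Lambda\otimes\psi$, and let $J$ be the stabilizer of $v$ in $Sp_4(\Z)$. After a Fourier transformation in $x$, the function $\phi_0$ becomes a multiple of $1_L\otimes\psi$. The group $J$ is then generated by $SL_2(\Z)$ acting on the variable $y$, the multiplications by $\ee(Q(x))$ and $\ee((x,y))$, and the substitution $y\mapsto y+x$. All of these fix $1_L\otimes\psi$. As $J$ maps onto the stabilizer of $v$ in $Sp_4(\Z/m)$, we have $\Gamma_1(N)\subset J\,\Gamma(m)$. So $\Gamma_1(N)$ fixes $\phi_0$ by (iii).

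Let $z=\pm m\zeta$, with the sign chosen so that $\phi=h(\xi)\phi_0$ for $\xi=z\otimes v/N$. Then $z\in L$ and $N$ divides $Q(z)$. For $\gamma\in\Gamma_1(N)$ write $\gamma v=v+Nu$. By (ii),
\[ r(\gamma)\phi=h(\xi+z\otimes u)\phi_0=\ee\big(\pm Q(z)\langle v,u\rangle/N\big)\,h(\xi)\,h(z\otimes u)\phi_0. \]
The scalar is 1, and $h(z\otimes u)$ fixes $\phi_0$ because $z$ lies in the even lattice $L$. \qed

\bigskip
The functions $\psi$ come from root systems of rank 4. They are the coefficients of the Macdonald identities which give the theta blocks of weight 2 in \cite{GSZ} and \cite{DW}. We recall the construction (compare \cite{KP}).

For an irreducible root system with dual Coxeter number $h$ and long roots of square length 2, equip the weight lattice with $Q(y)=|y|^2/2h$. Its dual $L_0$ is even, and is $h$ times the lattice spanned by the long roots. For a reducible system take the orthogonal sum. Let $W$ be the Weyl group and $\rho$ the Weyl vector. The only weight in the interior of the fundamental alcove of $W\ltimes L_0$ is $\rho$. So the $W$-anti-invariant functions on the weights modulo $L_0$ form a line, spanned by a function $\psi$ with $\psi(w\rho)=\det w$. The shortest vectors in its support are exactly the $w\rho$.

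The Weil representation commutes with $W$. Hence $SL_2(\Z)$ acts on this line by a character, which is determined by its value $\ee(Q(\rho))$ on $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. In the following 3 cases $Q(\rho)=1$, so $\psi$ is invariant:
\[
\begin{array}{l|l|l|l|c}
&\Lambda&Q&\rho&m\\ \hline
A_4&y\in\Z^5,\ \sum y_i=0&\frac1{10}\sum y_i^2&(2,1,0,-1,-2)&5\\[2pt]
A_1+C_3&y\in\Z^4,\ y_1+y_2+y_3\text{ even}&\frac1{16}(2y_0^2+y_1^2+y_2^2+y_3^2)&(1;3,2,1)&8\\[2pt]
C_2+G_2&(y_1,y_2;y')\in\Z^2\oplus\Z[e^{2\pi i/3}]&\frac1{12}(y_1^2+y_2^2+|y'|^2)&(2,1;\frac{5+\sqrt{-3}}2)&12
\end{array}
\]
In each case $\psi$ is supported on $\Lambda$ and $mQ(\Lambda)\subset\Z$. The dual $L$ of $\Lambda$ is respectively
\[ 5A_4^*,\qquad4\Z\oplus(8\Z^3+\Z(4,4,4)),\qquad6\Z^2\oplus4\sqrt{-3}\,\Z[e^{2\pi i/3}], \]
which is even. Being its own Fourier transform, $\psi$ is periodic under $L$. So Lemma \ref{level} applies.

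\bigskip\noindent
\textsc{Proof of Theorem \ref{neg}:} Choose the following data:
\[
\begin{array}{c|l|c|l|l}
N&&n&\zeta&\omega\\ \hline
20&A_4&4&(3,1,-1,-1,-2)&y_1\wedge y_3+y_3\wedge y_4+y_4\wedge y_1\\
30&A_4&6&(5,0,-1,-1,-3)&y_1\wedge y_3+y_3\wedge y_4+y_4\wedge y_1\\
24&A_1+C_3&3&(1;3,1,0)&y_1\wedge y_3\\
36&C_2+G_2&3&(2,1;1)&(y_1+y_2)\wedge\operatorname{Im}y'
\end{array}
\]
The numbers $mQ(\zeta)$ are $8,18,6,6$, so they are divisible by $n$. By Lemma \ref{level}, $\theta_\phi$ is a cusp form of weight 3 for $\Gamma_1(N)$. We have to show that it is nonzero.

Let $W_0\subset W$ be the following group. In the first two cases it permutes $y_1,y_3,y_4$. In the third it is the group of signed permutations of $y_1,y_3$. In the fourth it is generated by $(y_1,y_2)\mapsto(-y_2,-y_1)$ and complex conjugation of $y'$. Then $W_0$ preserves $\zeta+n\Lambda$, and acts on both $\omega$ and $\psi$ by the determinant.

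Consider the vectors $X\in\zeta+n\Lambda$ with $Q(X)=Q(\zeta)$. For $N=20$ and $30$ we have $\sum X_i^2=16$ and $36$ respectively. The congruences and $\sum X_i=0$ leave only the orbit $W_0\zeta$. For $N=24$ and $36$ there is in addition the single vector $(-2;0,-2,0)$, respectively $(-1,1;-2)$, which lies in the kernel of $\omega$. Hence the coefficient of $\ee(\tau_{11}Q(\zeta)/n^2+\tau_{22})$ in $\theta_\phi$ is a positive multiple of
\[ \sum_{w\in W}\det(w)\,\omega(\zeta,w\rho)\,\ee\big(\tau_{12}(\zeta,w\rho)/n\big). \]
The vector $\zeta$ is dominant and lies on exactly one wall, whose reflection $\sigma$ belongs to $W_0$. So $(\zeta,w\rho)$ is maximal exactly for $w=1$ and $w=\sigma$, and these two terms are equal. Finally $\omega(\zeta,\rho)$ equals $4$, $6$, $3$ and $\frac32\sqrt3$ respectively. Thus $\theta_\phi\ne0$, which proves the theorem and with it statement (2). \qed

\end{document}
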